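\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Q{\mathbb Q}\def\M{\mathbb M}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\1{\mathbf 1}\def\eps{\varepsilon}
\def\cG{\mathcal G}\def\cT{\mathcal T}\def\cN{\mathcal N}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cR{\mathcal R}
\def\hG{\widehat G}\def\tE{\widetilde\E}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}\def\pr{\operatorname{pr}}

\begin{document}
\title[Transience of the VRJP and extended states]{Transience of the Vertex Reinforced Jump Process and extended states of its random Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

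\begin{abstract}
Sabot and Zeng attached a non-negative random Schr\"odinger operator $H_\beta$ to the Vertex Reinforced Jump Process (VRJP) on an infinite graph. They asked whether the process is transient exactly when $H_\beta$ has extended states at the bottom of its spectrum. We prove that this is so on every regular tree and for every conductance, the critical one included. Near $0$, the spectrum is purely absolutely continuous if the VRJP is transient, and pure point if it is recurrent. When the degree is large, recurrence is equivalent to pure point spectrum at all energies, so the Anderson transition occurs at an explicit point. On every non-amenable Cayley graph, transience implies continuous spectrum in every neighbourhood of $0$. On $\Z^d$ we prove a weaker form of the equivalence: the VRJP is transient if and only if the lowest eigenfunctions in large boxes occupy a positive fraction of the volume.
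\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the link between two phase transitions: from recurrence to transience for the Vertex Reinforced Jump Process (VRJP), and from localized to extended states for a random Schr\"odinger operator.

Given a graph and a conductance $W>0$, the VRJP \cite{DV} jumps from its current position to a neighbour $y$ at rate $W(1+\ell_y)$, where $\ell_y$ is the time already spent at $y$. Sabot and Tarr\`es \cite{ST} showed that, after a time change, it is a mixture of Markov processes whose mixing field is the supersymmetric $H^{2|2}$ sigma model. Together with \cite{DS,DSZ}, this gave a phase transition on $\Z^d$, $d\ge3$, which is unique by \cite{Pou}. There is also a transition on non-amenable graphs \cite{ACK}, and on trees its location is known \cite{BS}.

The $H^{2|2}$ model was designed as a simplified picture of the Anderson transition. In \cite{STZ,SZ} it was expressed through an actual Schr\"odinger operator $H_\beta\ge0$ with a $1$-dependent potential. The VRJP only involves this operator at energy $0$. In the transient case it provides a positive solution of $H_\beta\psi=0$, but a solution at a single energy does not determine the spectral type. Sabot and Zeng \cite[Section~2.6]{SZ} put forward the following as the main question left by their work: does the transient regime coincide with the existence of extended states at the bottom of the spectrum?

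Collevecchio and Zeng \cite{CZ} proved that $H_\beta$ has pure point spectrum on $\Z^d$ for small $W$. Disertori, Rapenne, Rojas-Molina and Zeng \cite{DRRZ} showed that its density of states near $0$ behaves differently for small and for large $W$. A one-dimensional continuous version is studied in \cite{RS}, and a conjectural comparison with the Cauchy Anderson model in \cite{Sab}. To our knowledge, $H_\beta$ was not known to have continuous spectrum on any graph. For independent potentials, absolutely continuous spectrum is known on trees \cite{Kl,AW1,AL}, on the hyperbolic square lattice \cite{BO} and, at weak uniform disorder, on $\Z^d$ \cite{OA}. These results do not apply to $H_\beta$. Moreover, the question requires an argument that works arbitrarily close to the critical point.

We answer the question completely on the regular tree of degree $K+1$. The spectrum of $H_\beta$ near $0$ is purely absolutely continuous if
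\[
K\sqrt{\frac W{2\pi}}\int_\R e^{-W(\cosh t-1)}\,dt>1,
\]
which is the condition for transience, and it is pure point otherwise. For large $K$, the same condition decides whether there is any continuous spectrum at all. The implication from transience to continuous spectrum holds on all non-amenable Cayley graphs. On $\Z^d$ we obtain the equivalence for eigenfunctions in large boxes, but we do not determine the spectral type.

Here is why transience produces extended states. The function $\psi$ defines a reversible Markov process $(X_t)$, with entropy of order $t$ if the graph is non-amenable. We compare the Green function at energy $z$ with the heat kernel, both evaluated at $X_t$. The exponential rate $u(z)$ of their ratio is subharmonic, and $u(-s)$ is of order $-s$ for small $s>0$. This forces $u$ to be positive at some small positive energies. At such an energy the Green function has exponentially growing $\ell^1$ mass. Distant vertices then resonate with the origin too often for the spectrum to be pure point.

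Delocalization by resonances is due to Aizenman and Warzel \cite{AW1,AW2}. The relation between entropy and the decay of the Green function along a random walk is that of \cite{BHM}, and a random walk entropy criterion is used for the Anderson model in \cite{BO}. Subharmonicity of Lyapunov exponents is classical \cite{CS}. What is specific here is the use of the walk defined by $\psi$, for which energy $0$ lies exactly at the threshold for resonances throughout the transient phase. For localization we use the tree recursion of \cite{AAT} and fractional moments \cite{AM}, with an estimate sharp enough to reach the critical point.

\section{Statements of the results}
\subsection{Notations}
Throughout, $\cG$ is a Cayley graph of an infinite finitely generated group. Its vertex set is $V$, its degree is $D$, the identity is $o$, and $|x|$ is the distance from $o$ to $x$. Let $P$ be $W$ times the adjacency operator. We write $\P$ for the law $\nu_V^W$ of \cite{SZ}, which is characterized by
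\[
\E\,e^{-\sum_x a_x\beta_x}=e^{-W\sum_{x\sim y}\left(\sqrt{(1+a_x)(1+a_y)}-1\right)}\prod_x(1+a_x)^{-1/2}
\]
for finitely supported $a\ge0$, each edge being counted once. The operator
\[
H=H_\beta=2\beta-P
\]
is self-adjoint on the domain of $\beta$ in $\ell^2(V)$, and is a.s.\ non-negative. Its restriction to $\ell^2(\Lambda)$ is $H_\Lambda$.

We write $\|\cdot\|$ for the $\ell^2$ norm, $\C_+$ for the open upper half-plane, and $[Y]=\E\min(|Y|,1)$ for a random variable $Y$. The notation $O(\delta^\infty)$ means $O(\delta^p)$ for every $p$. Positive constants $c,C$ may depend on $\cG$ and $W$.

\subsection{The Anderson transition on regular trees}
Let $K\ge2$. The regular tree of degree $K+1$ is a non-amenable Cayley graph. Set
\[
\lambda=\lambda(W)=\sqrt{\frac W{2\pi}}\int_\R e^{-W(\cosh t-1)}\,dt .
\]
This function increases from $0$ to $1$. By the theorem of Basdevant and Singh \cite{BS} (see also \cite[Proposition~2.14]{PW}; the degree of the root plays no role), the VRJP is recurrent if $K\lambda\le1$ and transient if $K\lambda>1$.

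\begin{theorem}\label{T1}
Let $\cG$ be the regular tree of degree $K+1\ge3$, and let $W>0$.
\begin{enumerate}
\item[(i)] If the VRJP is transient, there is $\eps>0$ such that a.s.\ the spectrum of $H$ contains $(0,\eps)$ and is purely absolutely continuous there.
\item[(ii)] If the VRJP is recurrent, there is $\eps>0$ such that a.s.\ the spectrum of $H$ in $(0,\eps)$ is pure point.
\item[(iii)] There is a universal $K_0$ such that, if $K\ge K_0$ and the VRJP is recurrent, then a.s.\ the whole spectrum of $H$ is pure point.
\end{enumerate}
\end{theorem}

Thus, for $K\ge K_0$, the operator has continuous spectrum if and only if $K\lambda(W)>1$.

\subsection{Extended states on non-amenable graphs}
\begin{theorem}\label{T2}
Let $\cG$ be a non-amenable Cayley graph, and let $W$ be any conductance for which the VRJP is transient. Then a.s., for every $\eps>0$, the operator $H$ has a non-zero continuous component in $(0,\eps)$.
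\end{theorem}

\subsection{The bottom of the spectrum on $\Z^d$}
Let $\Lambda_n=[-n,n]^d\cap\Z^d$. Let $E_{n,1}\le E_{n,2}\le\cdots$ be the eigenvalues of $H_{\Lambda_n}$, with any choice of eigenfunctions $\varphi_{n,i}$. The participation ratio
\[
\pr(\varphi)=\frac{\left(\sum_x|\varphi(x)|\right)^2}{|\Lambda_n|\sum_x|\varphi(x)|^2}\in(0,1]
\]
measures the fraction of the box occupied by $\varphi$.

\begin{theorem}\label{T3}
Let $\cG=\Z^d$, $d\ge3$, and $W>0$. The following holds a.s.
\begin{enumerate}
\item[(i)] If the VRJP is transient, then $\liminf_n\pr(\varphi_{n,i})>0$ for every $i$. Moreover, dynamical localization fails at the bottom of the spectrum: for all $\eps,\alpha>0$,
\[
\sum_x|x|^\alpha\sup_{\tau\in\R}\left|\langle\delta_x,e^{\mathrm i\tau H}\1_{[0,\eps]}(H)\delta_o\rangle\right|=\infty .
\]
\item[(ii)] If the VRJP is recurrent, no low-energy eigenfunction is extended:
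\[
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \max\{\pr(\varphi_{n,i}):E_{n,i}\le\eps\}=0 .
\]
\end{enumerate}
\end{theorem}

\subsection{Open questions}
The spectral type on $\Z^d$ remains open. Theorem~\ref{T3}(i) does not exclude point spectrum with a localization length that diverges at $0$, and the proof of Theorem~\ref{T2} needs positive entropy. On general non-amenable graphs, we do not know whether the continuous spectrum is absolutely continuous, or whether recurrence implies localization near $0$. We also do not know whether one can take $K_0=2$.

\subsection{Organization of the paper}
Section~\ref{S3} gathers properties of the potential. Section~\ref{S4} studies the Markov process defined by $\psi$. Section~\ref{S5} contains the key estimate on resonances. Theorem~\ref{T2} is proved in Section~\ref{S6}, Theorem~\ref{T1} in Sections~\ref{S7} and~\ref{S8}, and Theorem~\ref{T3} in Section~\ref{S9}.

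\section{The random potential seen from one vertex}\label{S3}
\subsection{Conditional laws}
For $w\ge0$, consider the probability density
\[
q_w(\zeta)=(2\pi\zeta)^{-1/2}e^{-(\zeta-w)^2/(2\zeta)},\qquad \zeta>0.
\]
For finite $\Lambda$, let $\hat\eta$ be the restriction of $P\1_{\Lambda^c}$ to $\Lambda$, and let $\psi^\Lambda=H_\Lambda^{-1}\hat\eta$. Let $V_n$ be the ball of radius $n$. The next statement collects Propositions~1 and~3, Lemma~5 and Theorems~1 and~2 of \cite{SZ}.

\begin{theoA}[\cite{SZ}]\label{TA}
\begin{enumerate}
\item[(i)] The law $\P$ is invariant under automorphisms, ergodic and $1$-dependent. The variables $\beta_x^{\pm1}$ have all moments. For finite $\Lambda$, the density of $\beta_\Lambda$ is proportional to
\[
\1_{H_\Lambda>0}\,(\det H_\Lambda)^{-1/2}\exp\Big(-\sum_{x\in\Lambda}\beta_x-\tfrac12\langle\hat\eta,\psi^\Lambda\rangle\Big).
\]
\item[(ii)] Given $\beta_{\Lambda\setminus x}$, the variable $1/H_\Lambda^{-1}(x,x)$ has density $q_w$ with
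\[
w=w_x^\Lambda:=\psi^\Lambda(x)/H_\Lambda^{-1}(x,x)=\hat\eta(x)+(PH_{\Lambda\setminus x}^{-1}\hat\eta)(x).
\]
\item[(iii)] A.s., $H_{V_n}^{-1}$ and $\psi^{V_n}$ converge pointwise to finite equivariant limits $\hG$ and $\psi$. One has $\hG(x,y)=\lim_{s\downarrow0}(H+s)^{-1}(x,y)$, $H\psi=0$ and $\E\psi(x)\le1$. Either the VRJP is recurrent and $\psi=0$ a.s., or it is transient and $\psi>0$ everywhere a.s.
\end{enumerate}
\end{theoA}

The kernels of $e^{-tH_\Lambda}$ and $(H_\Lambda+s)^{-1}$ are non-negative, increase with $\Lambda$, and are the limits of their finite volume versions. Put $\zeta_x=1/\hG(x,x)$ and $w_x=\psi(x)\zeta_x$.

\begin{lemma}\label{Lcond}
The variable $w_x$ is a function of $\beta_{V\setminus x}$. Given $\beta_{V\setminus x}$, the variable $\zeta_x$ has density $q_{w_x}$.
\end{lemma}
\begin{proof}
We have $w_x=\lim w_x^{V_n}$, and $w\mapsto q_w$ is continuous in $L^1$. Test Theorem~\ref{TA}(ii) against a bounded continuous function of $1/H_{V_n}^{-1}(x,x)$ times a bounded local function of $\beta_{V\setminus x}$, and let $n\to\infty$.
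\end{proof}

In the recurrent case this gives $\E\hG(o,o)=\infty$. So $0$ belongs to the spectrum, and it is not an eigenvalue since $\hG$ is finite. In particular Theorems~\ref{T1}(ii) and~\ref{T3}(ii) are not vacuous.

\subsection{The resolvent}
For $z\notin[0,\infty)$, let $G_z=(H-z)^{-1}$ and $G_z^{(x)}=(H_{V\setminus x}-z)^{-1}$, the latter extended by zero. Define
\[
\phi_x=\frac{G_z(x,\cdot)}{G_z(x,x)}=\delta_x+G_z^{(x)}P\delta_x,\qquad m_x(z)=\zeta_x-\frac1{G_z(x,x)} .
\]
By the Schur complement formula, $\phi_x$ and $m_x$ are functions of $\beta_{V\setminus x}$, and
\begin{equation}\label{schur}
G_z(o,\cdot)=G_z^{(x)}(o,\cdot)+G_z(o,x)\phi_x,\qquad G_z(o,x)=\frac{\phi_x(o)}{\zeta_x-m_x}.
\end{equation}
For $z=E+\mathrm i\eta$ we have $\Im m_x=\eta\|\phi_x\|^2$, and $\|\phi_x\|$ increases as $\eta\downarrow0$. A real argument $E>0$ always denotes the limit $\eta\downarrow0$.

We use three classical facts; see \cite{AWb,CMR,SW}.
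\begin{enumerate}
\item[(F1)] The Cauchy transform $F$ of a non-zero finite signed measure $\rho$ has finite non-zero boundary values a.e., and $|\{E:|F(E)|>a\}|\le C\|\rho\|_{TV}/a$. On $\C_+$, the function $\log|F|$ is at most the Poisson integral of its boundary values. If $\rho\ge0$, its absolutely continuous part has density $\Im F/\pi$, and its singular part is carried by $\{\Im F=\infty\}$.
\item[(F2)] Fix $\beta_{V\setminus o}$. For $\zeta\in\R$, let $\rho_\zeta$ be the measure with Cauchy transform $1/(\zeta-m_o)$, so that $\rho_{\zeta_o}$ is the spectral measure of $\delta_o$. Then $\int_\R\rho_\zeta\,d\zeta$ is Lebesgue measure.
\item[(F3)] (Simon--Wolff.) If $\sup_{\eta>0}\|\phi_o\|<\infty$ for a.e.\ $E$ in an interval, then $\rho_\zeta$ is pure point in that interval for a.e.\ $\zeta$.
\end{enumerate}

On the tree, for $x\sim y$, let $T_{x,y}$ be the component of $y$ in $V\setminus x$. We write $T_y$ when $x$ is the parent of $y$, the root being $o$. The potentials on the $K+1$ branches at a vertex are independent, by $1$-dependence. Let $\Gamma_y(z)=(H_{T_y}-z)^{-1}(y,y)$, and let $\Gamma$ denote a variable with this law. Then
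\begin{equation}\label{rec}
\frac1{\Gamma_y}=2\beta_y-z-W^2\sum_{y'\text{ child of }y}\Gamma_{y'},\qquad \phi_o(x)=\prod_{y\in(o,x]}W\Gamma_y ,
\end{equation}
where $(o,x]$ is the geodesic without $o$. The first formula also holds for $1/G_z(o,o)$, with $K+1$ children. Both extend to $z=0$ by monotone limits, and $1/(2\beta_y)\le\Gamma_y(0)\le\hG(y,y)$.

For $|x|<n$, Theorem~\ref{TA}(ii) writes $w_x^{V_n}$ as the sum over $y\sim x$ of
\[
W\big(H_{T_{x,y}\cap V_n}^{-1}P\1_{V_n^c}\big)(y)=W\psi^{V_n}(y)-W^2H_{T_{x,y}\cap V_n}^{-1}(y,y)\,\psi^{V_n}(x).
\]
Each term converges. Hence $w_x=\sum_{y\sim x}w_{x,y}$, where the $w_{x,y}\ge0$ are i.i.d.\ and $w_{x,y}$ depends only on the potential in $T_{x,y}$.

\subsection{Integrability of $\psi$}
Moments of $\psi$ are studied in \cite{Rap,BLPS}. We need them at every transient conductance, so we include a proof.

\begin{proposition}\label{Pmom}
If the VRJP is transient, then $\E\psi(o)^p<\infty$ for every $p\in\R$.
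\end{proposition}
\begin{proof}
Number the vertices of a finite set $\Lambda$, and let $d_i$ be the pivots of Gaussian elimination in $H_\Lambda$. Starting from $P^1=P$ and $\eta^1=\hat\eta$, set, for $j,l>i$,
\[
P^{i+1}_{jl}=P^i_{jl}+P^i_{ji}P^i_{il}/d_i,\qquad \eta_j^{i+1}=\eta_j^i+P^i_{ji}\eta_i^i/d_i .
\]
Then $2\beta_i=d_i+P^i_{ii}$, $\det H_\Lambda=\prod d_i$, and $d_i\psi^\Lambda(i)=\eta_i^i+\sum_{j>i}P^i_{ij}\psi^\Lambda(j)$. The map $\beta_\Lambda\mapsto d$ sends $\{H_\Lambda>0\}$ onto $(0,\infty)^\Lambda$ with constant Jacobian. Both $\beta_i$ and $\psi^\Lambda(i)$ are Laurent polynomials in $d$ with non-negative coefficients, so they are log-convex functions of $v=\log d$. By Theorem~\ref{TA}(i), the density of $v$ is therefore log-concave. For $S\subset\Lambda$, put $\Psi^\Lambda=|S|^{-1}\sum_{x\in S}\psi^\Lambda(x)$. The set $\{(v,t):\log\Psi^\Lambda\le t\}$ is convex. By Pr\'ekopa's theorem on marginals \cite{Pre}, the function $t\mapsto\P(\log\Psi^\Lambda\le t)$ is log-concave.

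Fix $p>0$ and $0<\eps<4^{-2p}/2$, and let $a=\E\psi(o)>0$. Approximate $\psi(o)$ in $L^1$ by a local function and apply the law of large numbers to distant translates. This gives a finite $S$ such that $\Psi=|S|^{-1}\sum_S\psi$ lies in $(a/2,2a)$ with probability greater than $1-\eps$. The same holds for $\Psi^{V_n}$ when $n$ is large. Log-concavity gives
\[
\P(\Psi^{V_n}\le4^{-j}a/2)\le(2\eps)^j,\qquad j\ge0.
\]
Thus $\E\Psi^{-2p}<\infty$ by Fatou's lemma. Since $H\psi=0$, we have $W\psi(y)\le2\beta_x\psi(x)$ for $x\sim y$. So $\Psi/\psi(o)$ has all positive moments, and $\E\psi(o)^{-p}<\infty$.

Finally, by Lemma~\ref{Lcond}, the conditional density of $\log\psi(o)$ is proportional to $e^{-t/2-w_o\cosh t}$. This gives $\E\psi(o)^{1+p}=\E\psi(o)^{-p}$.
\end{proof}

\section{The Markov process associated with $\psi$}\label{S4}
In Sections~\ref{S4}--\ref{S7} the VRJP is transient.

\subsection{Stationarity}
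Let $(X_t)$ start at $o$ and jump from $x$ to $y\sim x$ at rate $W\psi(y)/\psi(x)$. Its total rate at $x$ is $2\beta_x$. By $1$-dependence and path counting, the set $\{x:\beta_x>M\}$ has only finite components for large $M$. The jump chain therefore visits its complement infinitely often, and there is no explosion. With $k_t(x,y)=e^{-tH}(x,y)$, the transition probabilities are
\[
p_t(x,y)=k_t(x,y)\psi(y)/\psi(x),
\]
as one sees by first killing the process outside a finite set. Note that $k_t(o,x)\to0$ as $t\to\infty$, since $0$ is not an eigenvalue.

Let $\chi=\E\psi(o)^2$ and $d\P^*=\chi^{-1}\psi(o)^2d\P$. We write $\Q$ for probability and expectation when $\beta$ has law $\P^*$ and $X$ is the above process. Thus
\begin{equation}\label{Q}
\Q\,F(\beta,o,X_t)=\chi^{-1}\,\E\sum_x\psi(o)k_t(o,x)\psi(x)F(\beta,o,x).
\end{equation}
If $F$ is invariant under the group, translating the term $x$ by $x^{-1}$ shows that $o$ and $X_t$ can be exchanged in \eqref{Q}. In particular, the potential seen from $X_t$ has law $\P^*$.

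We abbreviate $\mathbf k_t=k_t(o,X_t)$. For $t\ge1$,
\begin{equation}\label{L2}
\Q|X_t|^2\le Ct^2,\qquad \Q\log^2\mathbf k_t\le Ct^2 .
\end{equation}
The first bound holds because the number of jumps has compensator $\int_0^t2\beta_{X_v}dv$, with a stationary square integrable integrand. For the second, $\sum_x(2D)^{-|x|}\le2$ gives
\[
\Q\big(p_t(o,X_t)\le e^{-v}(2D)^{-|X_t|}\big)\le2e^{-v},
\]
and $\log\psi(o)\in L^2(\P^*)$.

By stationarity, $\Q\log\mathbf k_t=\Q\log p_t(o,X_t)$. Jensen's inequality applied to $(2D)^{-|X_t|}/p_t(o,X_t)$ then gives
\begin{equation}\label{gibbs}
\log(2D)\,\Q|X_t|\ge-\Q\log\mathbf k_t-\log2 .
\end{equation}

\subsection{Entropy and density of states}
From here to the end of Section~\ref{S7}, $\cG$ is non-amenable. Let $\cN(E)=\E\,\1_{[0,E]}(H)(o,o)$.

\begin{lemma}\label{Lent}
We have $\Q\log\mathbf k_t\le-ct$ for all $t>0$, and $\cN(E)=O(E^\infty)$ as $E\downarrow0$.
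\end{lemma}
\begin{proof}
Put $c_{xy}=W\psi(x)\psi(y)$. For finitely supported real $f$,
\begin{equation}\label{gs}
\langle\psi f,H\psi f\rangle=\sum_{x\sim y}c_{xy}(f(x)-f(y))^2 .
\end{equation}
Non-amenability gives $\iota>0$ with $\iota\sum f^2\le\sum_{x\sim y}|f(x)^2-f(y)^2|$. For $a>0$ we also have
\[
a|f(x)^2-f(y)^2|\le c_{xy}(f(x)-f(y))^2+\frac{a^2}{2c_{xy}}(f(x)^2+f(y)^2).
\]
Hence, on finitely supported functions,
\[
H\ge U_a,\qquad U_a(x)=\psi(x)^{-2}\Big(\iota a-a^2\sum_{y:\,y\sim x}\frac1{2c_{xy}}\Big).
\]

By Proposition~\ref{Pmom}, $\E^*U_a(o)>0$ for small $a$. For finite $\Lambda$, the entries of $e^{-t(H-U_a)_\Lambda}$ are at most $1$. The Feynman--Kac formula and monotone convergence give
\[
k_t(o,x)\,\Q\Big[e^{\int_0^tU_a(X_v)dv}\,\Big|\,\beta,\ X_t=x\Big]\le1 .
\]
By Jensen's inequality and stationarity, $\Q\log\mathbf k_t\le-t\,\E^*U_a(o)$.

Now take $a=\sqrt E$ and $\Pi=\1_{[0,E]}(H)$. The inequality $2E\le H+(2E-U_a)_+$ extends by truncation to the vector $\Pi\delta_o$. It gives
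\[
E\,\Pi(o,o)\le\sum_x(2E-U_a(x))_+\Pi(o,x)^2 .
\]
Taking expectations and exchanging $o$ and $x$, we get $E\,\cN(E)\le\E(2E-U_a(o))_+$. The last variable is bounded in $L^2$. It vanishes if $\psi(o)^2\le\iota/(4a)$ and $\sum_{y\sim o}1/c_{oy}\le\iota/a$. By Proposition~\ref{Pmom}, these conditions fail with probability $O(E^\infty)$.
\end{proof}

By Lemma~\ref{Lcond} and \eqref{schur}, a resonance $\zeta_x\approx m_x$ is possible only when $m_x$ is close to the positive half-line. The next lemma shows that the sign of $m_x$ is rarely an obstacle. Set
\[
\kappa(E)=\P\big(m_o(E)\in(-\infty,0]\big)^{1/4}.
\]

\begin{lemma}\label{Lkappa}
We have $\int_0^\delta\kappa(E)\,dE=O(\delta^\infty)$.
\end{lemma}
\begin{proof}
Let $\delta\le1$, let $\rho$ be the spectral measure of $\delta_o$, and put
\[
a=\int_{[0,2\delta]}\frac{d\rho(v)}v,\qquad b=\int_{(2\delta,\infty)}\frac{d\rho(v)}{v^2}.
\]
By Lemma~\ref{Lent}, $\E a=O(\delta^\infty)$. Since $\hG(o,o)\ge1/(2\beta_o)$, the condition $a\le1/(4\beta_o)$ implies $b\ge(\hG(o,o)-a)^2\ge1/(4\beta_o)^2$. For $E\in(0,\delta)$,
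\[
G_E(o,o)-\hG(o,o)=E\int\frac{d\rho(v)}{v(v-E-\mathrm i0)} .
\]
The part $v>2\delta$ of the integral is at least $b$. By (F1), the other part has modulus less than $b$ outside a set of energies of measure $Ca/b$. Outside this set $\Re G_E(o,o)>\hG(o,o)$, which excludes $m_o(E)\in(-\infty,0]$. In all cases, then,
\[
|\{E\in(0,\delta):m_o(E)\in(-\infty,0]\}|\le\min\big(1,C(1+\beta_o^2)a\big)\le C(1+\beta_o)\sqrt a .
\]
Take expectations and apply H\"older's inequality.
\end{proof}

\subsection{The Green function along the process}
Define
\[
u_t(z)=\frac1t\,\Q\log\frac{|G_z(o,X_t)|}{\mathbf k_t},
\]
with boundary values for $z>0$ and with $G_0=\hG$.

\begin{lemma}\label{Lneg}
For all large $t$,
\begin{align}
u_t(-s)&\ge-s-C/t&&(0\le s\le1),\label{low}\\
u_t(-s)&\le t^{-1}\log_+(2/s)-cs\1_{s\le1}&&(s>0).\label{up}
\end{align}
\end{lemma}
\begin{proof}
We have $G_{-s}=\int_0^\infty e^{-sv}k_v\,dv$ and $k_{t+v}(o,x)\ge k_v(o,o)k_t(o,x)$. Hence $G_{-s}(o,x)\ge e^{-st}k_t(o,x)/(2\beta_o+s)$, which gives \eqref{low}.

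Since $\sum_xG_{-s}(o,x)\psi(x)=\psi(o)/s$, Jensen's inequality gives $u_t(-s)\le t^{-1}\log(1/s)$. For $s_0=4WD^3+1$, expanding in powers of $P$ gives $G_{-s_0}(o,x)\le2(2D)^{-2|x|}$. By \eqref{gibbs} and Lemma~\ref{Lent},
\[
u_t(-s_0)\le t^{-1}(\Q\log\mathbf k_t+C)\le-c
\]
for large $t$. Finally, $s\mapsto u_t(-s)$ is convex, since Laplace transforms of positive functions are log-convex. Interpolation between $s/2$ and $s_0$ gives \eqref{up}.
\end{proof}

\section{The resonance estimate}\label{S5}
\begin{proposition}\label{Pres}
Let $J\subset(0,1)$ be a Borel set such that $m_o(E)$ is a.s.\ real for a.e.\ $E\in J$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\cG$ is a regular tree;
\item[(b)] for a.e.\ $E\in J$, $\sup_{\eta>0}\|\phi_o\|<\infty$ a.s.\ on $\{m_o(E)>0\}$.
\end{enumerate}
Then, for every bounded measurable $f\ge0$,
\[
\limsup_{t\to\infty}\int_Jf(E)u_t(E)\,dE\le C\int_Jf(E)\kappa(E)\,dE .
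\]
\end{proposition}
\begin{proof}
Let $\M$ be the product of Lebesgue measure on $J$ and $\Q$. Put $\cA_x=\{m_x(E)>0\}$ and
\[
L_t=\frac1t\log_+\frac{|G_E(o,X_t)|}{\mathbf k_t}\le\frac1t\log_+|G_E(o,X_t)|+\frac1t|\log\mathbf k_t| .
\]
By (F1), the first term on the right is $O(1/t)$ in $L^2(\M)$. By \eqref{L2}, the second is bounded in $L^2(\Q)$. For a.e.\ $E\in J$, stationarity and Proposition~\ref{Pmom} give $\Q(\cA_o^c\cup\cA_{X_t}^c)\le2\P^*(\cA_o^c)\le C\kappa(E)^2$. This event therefore contributes at most $C\int_Jf\kappa+o(1)$. Since $L_t$ is bounded in $L^2(\M)$, it remains to show that, for every $\delta>0$,
\begin{equation}\label{goal}
\M\big(\cA_o\cap\cA_{X_t}\cap\{L_t>\delta\}\big)\longrightarrow0 .
\end{equation}

We work at $z=E+\mathrm i\eta$. For $x\ne o$, let $S_x=T_x$ in case (a), and $S_x=\{x\}$ in case (b). In both cases $G_z^{(x)}(o,\cdot)$ vanishes on $S_x$, and the sets $S_x$ with $|x|$ fixed are disjoint.

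\smallskip\noindent{\it Step 1: counting resonances.}
For $M\ge1$, let $\cB_x$ be the event that
\begin{gather*}
M^{-1}\le\Re m_x\le M,\qquad w_x\le M,\qquad \Im m_x\le|\phi_x(o)|\le M,\\
\|G_z^{(x)}(o,\cdot)\|+\|\phi_x\|\le M\|\phi_x\1_{S_x}\| .
\end{gather*}
It depends only on $\beta_{V\setminus x}$. Let
\[
\cR_x=\cB_x\cap\big\{|\phi_x(o)|\le\zeta_x-\Re m_x\le2|\phi_x(o)|\big\}.
\]
For $w\le M$, the density $q_w$ is bounded below on $[1/M,3M]$. Lemma~\ref{Lcond} thus gives $\P(\cR_x)\ge c_M\E[|\phi_x(o)|;\cB_x]$.

On $\cR_x$, \eqref{schur} gives $1/3\le|G_z(o,x)|\le1$, and then
\[
\|G_z(o,\cdot)\|\le M\|\phi_x\1_{S_x}\|\le3M\|G_z(o,\cdot)\1_{S_x}\| .
\]
So at most $9M^2$ of the events $\cR_x$ occur on each sphere. It follows that
\[
\sum_{0<|x|\le t^2}\E[|\phi_x(o)|;\cB_x]\le C_Mt^2 .
\]
By \eqref{Q}, uniformly in $z$,
\begin{equation}\label{count}
\Q\Big(\cB_{X_t},\ 0<|X_t|\le t^2,\ \psi(o)\psi(X_t)\le M,\ |\phi_{X_t}(o)|\ge\frac{e^{\delta t}\mathbf k_t}M\Big)\le C_Mt^2e^{-\delta t}.
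\end{equation}

\smallskip\noindent{\it Step 2: comparing branches.}
We claim that on $\cA_{X_t}\cap\{X_t\ne o\}$, the ratio $\|\phi_{X_t}\|/\|\phi_{X_t}\1_{S_{X_t}}\|$ is tight under $\M$, uniformly in $t$ and $\eta\le1$. In case (b), this follows from the hypothesis and stationarity, since $\phi_x(x)=1$.

In case (a), let $Y_y=W^2\|(H_{T_y}-z)^{-1}\delta_y\|^2$. Then
\[
\|\phi_o\|^2=1+\sum_{y\sim o}Y_y,\qquad Y_y=|W\Gamma_y|^2\Big(1+\sum_{y'\text{ child of }y}Y_{y'}\Big).
\]
By stationarity and $\P^*\ll\P$, it suffices to show, for a.e.\ $E$, that the ratio of two independent copies of $Y_y$ is tight for $\eta\le1$. We use a quantile argument in the spirit of \cite{AW1}.

Let $0<\eps<1/4$. By (F1) there is $\theta>0$ with $\P(|W\Gamma|^2<\theta)\le\eps$ for all $\eta\le1$. Then $F(a)=\P(Y_y<a)$ satisfies $F(\theta a)\le F(a)^2+\eps$. Choose $a$ with $F(a)\le1-2\eps\le\P(Y_y\le a)$. The iterates of $v\mapsto v^2+\eps$ started at $1-2\eps$ fall below $2\eps$ after some number $j=j(\eps)$ of steps. Hence $\P(\theta^ja\le Y_y\le a)\ge1-4\eps$, which proves the claim.

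\smallskip\noindent{\it Step 3: conclusion.}
Let $\mathcal E=\cA_o\cap\cA_{X_t}\cap\{|G_z(o,X_t)|>e^{\delta t}\mathbf k_t\}$. By Fatou's lemma, the left side of \eqref{goal} is at most $\liminf_{\eta\downarrow0}\M(\mathcal E)$. The event $\mathcal E$ is symmetric in $o$ and $X_t$. So $\M(\mathcal E)\le2\M(\mathcal E')$, where $\mathcal E'=\mathcal E\cap\{\|\phi_o\|\le\|\phi_{X_t}\|\}$. On $\mathcal E'$, with $x=X_t$, \eqref{schur} gives
\[
\|G_z^{(x)}(o,\cdot)\|\le\big(|G_z(o,o)|+|G_z(o,x)|\big)\|\phi_x\| .
\]
By stationarity and (F1), the variables
\[
\psi(o),\quad\psi(x),\quad w_x,\quad|G_E(o,o)|,\quad|G_E(o,x)|,\quad|G_E(x,x)|^{\pm1},\quad m_x(E)^{\pm1}\1_{\cA_x}
\]
are tight under $\M$, uniformly in $t$. At fixed $t$ we have $\Im m_x(z)\to0$ as $\eta\downarrow0$, whereas $|\phi_x(o)|\ge e^{\delta t}\mathbf k_t/|G_z(x,x)|$ on $\mathcal E$. Also $\Q(0<|X_t|\le t^2)\to1$.

Together with Step~2, this shows that the part of $\mathcal E'$ outside the event in \eqref{count} has measure tending to $0$ as $\eta\downarrow0$, then $t\to\infty$, then $M\to\infty$. So \eqref{count} proves \eqref{goal}.
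\end{proof}

\section{Continuous spectrum on non-amenable graphs: proof of Theorem~\ref{T2}}\label{S6}
Suppose that the theorem fails. By ergodicity, there is $\eps\in(0,1)$ such that a.s.\ $H$ has no continuous component in $J=(0,\eps)$. Then $m_o(E)$ is a.s.\ real for a.e.\ $E\in J$.

We check hypothesis (b) of Proposition~\ref{Pres}. Fix $\beta_{V\setminus o}$, and let $B$ be the set of $E\in J$ with $m_o(E)\in(0,\infty)$ and $\sup_\eta\|\phi_o\|=\infty$. For $\zeta\le0$, (F1) gives $\rho_\zeta(B)=0$. For a.e.\ $\zeta>0$, the measure $\rho_\zeta$ is atomic in $J$, by Lemma~\ref{Lcond}. It has no atom in $B$, because at an atom
\[
\|\phi_o\|^2=\Im m_o/\eta\le|\zeta-m_o|/\eta
\]
stays bounded. So $|B|=0$ by (F2), and Proposition~\ref{Pres} applies.

Let $0<s<1/2$. Let $\omega_s$ be the average of the Poisson kernels of the points of the half-circle $\{z\in\C_+:|z+s|=s/2\}$. It is a probability density, bounded on $[-s/4,\infty)$, and
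\[
\omega_s(E)\le Cs/E^2\quad(E>0),\qquad \omega_s(E)\ge cs/E^2\quad(E\le-2s).
\]
The function $\log|G_z(o,x)|$ is subharmonic off $[0,\infty)$ and invariant under conjugation of $z$. The mean value inequality at $-s$, followed by (F1), gives
\[
u_t(-s)\le\int_\R\omega_s(E)u_t(E)\,dE .
\]
The exchange with $\Q$ is allowed because the positive part of the integrand is integrable.

Let $t\to\infty$. By \eqref{low}, the lower limit of the left side is at least $-s$. We bound the upper limit of the right side on three ranges.
\begin{itemize}
\item By \eqref{up}, the negative axis contributes at most $-cs\int_{2s}^1dv/v$.
\item By Proposition~\ref{Pres} and Lemma~\ref{Lkappa}, $J$ contributes at most $Cs\int_0^1\kappa(E)E^{-2}dE\le C's$.
\item By (F1) and \eqref{L2}, the range $[\eps,\infty)$ contributes at most $Cs/\eps$.
\end{itemize}
Dividing by $s$ gives $-1\le-c\log(1/(2s))+C/\eps$. This is false for small $s$.\qed

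\section{Absolutely continuous spectrum on trees: proof of Theorem~\ref{T1}(i)}\label{S7}
On the tree we can bound $u_t(E)$ from below at almost every small energy. The main step is an expansion of $\Gamma$ that is uniform up to the real axis. Write $\Gamma_y'(0)=H_{T_y}^{-2}(y,y)$.

\begin{lemma}\label{Ltaylor}
There is $\eps>0$ such that, for $z\in\C_+$ with $|z|<\eps$,
\[
\P\big(|\Gamma(z)-\Gamma(0)-z\Gamma'(0)|>|z|^{3/2}\big)=O(|z|^\infty).
\]
Moreover $\sup_{z\in\C_+}\E|\Gamma(z)|^{1/2}<\infty$.
\end{lemma}
\begin{proof}
{\it Step 1: decoupling.}
Since $q_w$ has mean $w+1$, Lemma~\ref{Lcond} gives $\E w_x^{-p}\le\E\psi(x)^{-p}<\infty$ for $p\ge1$. Also $\P(w_{x,y}\le a)^{K+1}\le\P(w_x\le(K+1)a)$. So $w_{x,y}$ has all negative moments.

Take either $z\in\C_+\cup\{0\}$ and $\sigma\in(0,1)$, or $z=0$ and $\sigma=2$. For $x\in\Lambda$, the entry $F=(H_\Lambda-z)^{-1}(x,x)$ has the form $1/(\zeta_x-m)$, where $m$ is a function of $\beta_{V\setminus x}$. When $z=0$ we have $F\le1/\zeta_x$. Now $\sup q_w\le C(1+1/w)$ and $\int\zeta^{-2}q_w(\zeta)d\zeta=w^{-2}+w^{-3}$. Hence, for any $y\sim x$,
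\begin{equation}\label{apriori}
\E\big[|F|^\sigma\,\big|\,\beta_{V\setminus x}\big]\le C_\sigma(1+w_{x,y}^{-3}).
\end{equation}
This proves the last assertion of the lemma.

For a geodesic $y_0,\dots,y_{n+1}$, let $\tau_n(z)=(H_{V\setminus\{y_0,y_{n+1}\}}-z)^{-1}(y_1,y_n)$, with $\tau_0=1/W$. Put $a_n=\E|\tau_n(z)|^\sigma$. Cutting a geodesic at a vertex $x$ gives $\tau_{n+j+1}=W^2\tau_nF\tau_j'$, where $F$ is a diagonal entry at $x$ and $\tau_n,\tau_j'$ depend on two different branches at $x$. Apply \eqref{apriori} with $y$ in a third branch. By independence of the branches, $a_{n+j+1}\le C_0a_na_j$, where $C_0$ does not depend on $z$. Thus
\begin{equation}\label{submult}
A_{n+j+1}\le A_nA_j,\qquad A_n:=C_0K^{n+1}a_n .
\end{equation}
Similarly, let $\Lambda$ be $V$ or $T_x$, and let $x'\in\Lambda$ be at distance $n+1$ from $x$. Then $(H_\Lambda-z)^{-1}(x,x')=W^2F\tau_nF'$, with $F'=(H_{\Lambda\setminus x}-z)^{-1}(x',x')$. Applying \eqref{apriori} at $x$ and then at $x'$, with neighbours off the geodesic, gives
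\begin{equation}\label{ends}
\E|(H_\Lambda-z)^{-1}(x,x')|^\sigma\le Ca_n .
\end{equation}

\smallskip\noindent{\it Step 2: exponential decay in $\ell^2$ at $z=0$.}
By Lemma~\ref{Lent}, $\E\|H^{-N}\delta_o\|^2<\infty$ for all $N$. Take $z=0$ and $\sigma=2$. Since $\tau_n(0)\le\hG(y_1,y_n)$, we have $A_n\to0$. By \eqref{submult} and \eqref{ends}, $\sum_{|x|=n}\E\hG(o,x)^2$ decays exponentially. Moreover $H^{-N}=\int_0^\infty t^{N-1}k_t\,dt/(N-1)!$, so
\[
H^{-N}(o,x)^2\le C_N\hG(o,x)H^{-(2N-1)}(o,x).
\]
By the Cauchy--Schwarz inequality, there is $\alpha>0$, independent of $N$, such that
\begin{equation}\label{l2decay}
\sum_{|x|=n}\E\,H^{-N}(o,x)^2\le C_Ne^{-4\alpha n}.
\end{equation}

\smallskip\noindent{\it Step 3: slow growth of fractional moments.}
Fix $\sigma\in(1/2,1)$ with $K^{1-\sigma}<e^\alpha$. Eliminating the vertices outside $V_n$, in finite volume and then in the limit, gives
\[
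\psi(o)=\sum_{|x|=n}\ \sum_{y\text{ child of }x}\hG(o,x)w_{x,y}.
\]
Each term has expectation at most $K^{-n}$. By H\"older's inequality, $\E\hG(o,x)^\sigma\le CK^{-\sigma|x|}$. We can therefore fix $j$ such that $A_j<e^{\alpha(j+1)}$ at $z=0$.

The variable $\tau_j(z)$ is a rational function of $z$, of the potential on the geodesic, and of the copies of $\Gamma(z)$ attached to it. This function is continuous at the values corresponding to $z=0$. The variables $|\tau_j(z)|^\sigma$ are uniformly integrable, by \eqref{submult} with $j=0$ and an exponent in $(\sigma,1)$. So there is $\delta>0$ such that $A_j<e^{\alpha(j+1)}$ whenever
\begin{equation}\label{boot}
|z|\le\delta,\qquad[\Gamma(z)-\Gamma(0)]\le\delta .
\end{equation}
Under \eqref{boot}, we get $A_n\le Ce^{\alpha n}$ for all $n$.

\smallskip\noindent{\it Step 4: the expansion.}
For $T=T_x$, the resolvent identity gives
\[
\Gamma_x(z)=\sum_{i<N}z^iH_T^{-i-1}(x,x)+z^Nr_N,\qquad r_N=\sum_{x'\in T}(H_T-z)^{-1}(x,x')H_T^{-N}(x',x).
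\]
Define $r<1$ by $1/r=1/\sigma+1/2$. Under \eqref{boot}, H\"older's inequality on each sphere, with \eqref{ends} and \eqref{l2decay}, gives
\[
\E|r_N|^r\le C_N\sum_ne^{\alpha nr/\sigma}e^{-2\alpha nr}\le C_N'.
\]
For $N=1$, this shows that \eqref{boot} implies $[\Gamma(z)-\Gamma(0)]\le C|z|^r$. The left side is continuous on $\C_+$ and tends to $0$ as $z\to0$ along the imaginary axis. By connectedness, \eqref{boot} holds on a half-disc around $0$.

The coefficients of the expansion have all moments, since $H_T^{-i}(x,x)^p\le H^{-ip}(x,x)$ for integers $p\ge1$. The lemma follows from Markov's inequality with $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(i)]
By Fatou's lemma, the bounds of Lemma~\ref{Ltaylor} hold at a.e.\ small $E>0$. Since $m_o(E)=E+W^2\sum_{y\sim o}(\Gamma_y(E)-\Gamma_y(0))$, they give $\kappa(E)=O(E^\infty)$. Put
\[
\Delta_y=\Big(\log\Big(1+\frac E{4\beta_y}\Big)-\log\frac{|\Gamma_y(E)|}{\Gamma_y(0)}\Big)_+ .
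\]
We have $\Gamma_y'(0)\ge\Gamma_y(0)^2$ and $\Gamma_y(0)\ge1/(2\beta_y)$. So $\Delta_y=0$ if $8\beta_y^2\sqrt E\le1$ and the error in Lemma~\ref{Ltaylor} is at most $E^{3/2}$. Hence $\P(\Delta_y>0)=O(E^\infty)$. By \eqref{rec}, $1/\Gamma_y(E)$ and $1/G_E(o,o)$ have bounded moments of order $1/2$. Also $\E\hG(o,o)<\infty$. Therefore $\E\Delta_y^4\le C$, and $\E\Delta_y^2=O(E^\infty)$.

Each vertex $y\in(o,X_t]$ has been entered from its parent by time $t$. Let $F_y\ge0$ be an invariant function of the potential and of this directed edge. Counting jumps and using stationarity, we get
\[
\Q\sum_{y\in(o,X_t]}F_y\le t\,\E^*\sum_{y\sim o}W\frac{\psi(y)}{\psi(o)}F_y\le Ct\,(\E F_y^2)^{1/2}.
\]
Apply this to $\Delta_y$ and to $\1_{\beta_y>M}$. By \eqref{gibbs} and Lemma~\ref{Lent}, $\Q|X_t|\ge ct-C$. For large $M$, the geodesic therefore contains on average at least $ct/2-C$ vertices with $\beta_y\le M$. The product formula in \eqref{rec}, and \eqref{low} at $s=0$, now give
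\[
u_t(E)\ge cE-O(E^2)-C/t
\]
for a.e.\ small $E$.

Let $J$ be the set of $E\in(0,\eps)$ at which $\Gamma(E)$ is a.s.\ real. Proposition~\ref{Pres}(a) gives $\int_J(cE-O(E^2))\,dE\le0$. So $|J|=0$ if $\eps$ is small. By \eqref{rec}, the probability $q$ that $\Gamma(E)$ is real satisfies $q=q^K$. Thus $q=0$ for a.e.\ $E\in(0,\eps)$.

Consequently, a.s., $\Im m_o(E)>0$ on $(0,\eps)$ outside a null set that depends only on $\beta_{V\setminus o}$. By (F1), the spectral measure of $\delta_o$ has positive density a.e.\ on $(0,\eps)$, and its singular part there is carried by that null set. By (F2) and Lemma~\ref{Lcond}, this singular part vanishes a.s. The same holds at every vertex.
\end{proof}

\section{Localization on trees: proof of Theorem~\ref{T1}(ii) and (iii)}\label{S8}
The VRJP is now recurrent, so $\lambda\le1/K\le1/2$.

\subsection{A transfer operator}
Apply Theorem~\ref{TA}(ii) to $\Lambda=T_y\cap V_n$. We have $W\le w_y^\Lambda\le W+w_y^{V_n}$, and $w_y^{V_n}\to0$. As in Lemma~\ref{Lcond}, the variable
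\[
\xi_y=\frac1{W\Gamma_y(0)}
\]
is therefore independent of $\beta_{T_y\setminus y}$, and $W\xi_y$ has density $q_W$. This is the inverse Gaussian environment of \cite{ChZ}. A change of variables gives
\[
\E[\xi^{-1/2}f(\xi)]=\lambda\,\tE f(\xi),
\]
where, under $\tE$, $\log\xi$ has the even density $\pi(t)=e^{-W\cosh t}/Z$, with $Z$ the normalizing constant.

For $z\in\C_+$, define $\mu_y$ by $W\Gamma_y(z)=1/(\xi_y-\mu_y)$. Subtracting \eqref{rec} at $z$ and at $0$ gives
\begin{equation}\label{mu}
\mu_y=\frac zW+\sum_{y'\text{ child of }y}\Phi(\xi_{y'},\mu_{y'}),\qquad\Phi(\xi,\mu)=\frac\mu{\xi(\xi-\mu)} .
\end{equation}
Along a path $y_1,y_2,\dots$ directed towards the root, this reads $\mu_{y_{i+1}}=\Phi(\xi_{y_i},\mu_{y_i})+b_i$. Here $b_i$ is $z/W$ plus the contributions of the $K-1$ siblings of $y_i$. The variables $\mu_{y_1},\xi_{y_1},b_1,\xi_{y_2},b_2,\dots$ are independent, since each is independent of the preceding ones. Let $b=b(z)$ have the common law of the $b_i$. Then
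\begin{equation}\label{transfer}
\E\prod_{i=1}^n|W\Gamma_{y_i}(z)|^{1/2}\le\lambda^n\|\cT^n1\|_\infty,\qquad
\cT f(\mu)=\tE\Big[\Big|1-\frac\mu\xi\Big|^{-1/2}f\big(\Phi(\xi,\mu)+b\big)\Big],
\end{equation}
where $b$ is independent of $\xi$ and $\mu$ ranges over $\C$. At $z=0$, the left side equals $\lambda^n$. The next lemma shows that a non-zero $b$ strictly improves this rate. This gain is what covers the critical case $K\lambda=1$.

\begin{lemma}\label{Lcontr}
Assume $\lambda\le1/2$. There is $\delta=\delta(W)\in(0,1]$ with the following property. For every $\delta'>0$ there are $c,C>0$ such that
\[
\|\cT^n1\|_\infty\le Ce^{-cn}
\]
for every complex random variable $b$ with $\delta'\le[b]\le\delta$. One can take $\delta=1$ when $W$ is below a universal constant.
\end{lemma}
\begin{proof}
The function $R(v)=|1-e^{-v}|^{-1/2}-\1_{v>0}$ is non-negative, integrable, and at most $Ce^{-v}$ for $v\ge1$. We have
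\begin{equation}\label{weight}
|1-\mu/\xi|^{-1/2}\le\1_{\xi>|\mu|}+R(\log(\xi/|\mu|)).
\end{equation}
The bounds $\pi(t)\le Z^{-1}\min(1,2e^t/W)$ and $\tE\xi^{-1}\le2/(WZ)$ give, with a universal $C$,
\begin{equation}\label{theta}
\theta(\mu):=\tE R(\log(\xi/|\mu|))\le CZ^{-1}\min(1,|\mu|/W).
\end{equation}
Let $g(\mu)=\frac1{10}\min(|\mu|/a,1)$. We will choose $a\in(0,1]$, $a'>0$, $j\ge1$ and $\delta$ so that
\begin{align}
\tE g(\Phi(\xi,\mu)+v)&\ge2g(\mu)+2\theta(\mu)&&\text{for }|\mu|\le a',\ v\in\C,\label{inner}\\
\cT^j1(\mu)&\le4/5&&\text{for }|\mu|>a',\ [b]\le\delta.\label{outer}
\end{align}

\smallskip\noindent{\it These two bounds suffice.}
Put $h=1-g$, so that $9/10\le h\le1$. For $|\mu|\le a'$, \eqref{weight} and \eqref{inner} give
\[
\cT h(\mu)\le1-\tE g(\Phi+b)+\theta(\mu)\le h(\mu)-\tfrac12\tE g(\Phi+b).
\]
The last expectation is at least $2g(\mu)$. Since $g$ is subadditive, it is also at least $\delta'/10-\tE g(\Phi)$, and $\tE g(\Phi)\to0$ as $\mu\to0$. It is therefore bounded below by a positive constant depending only on $W$ and $\delta'$. Thus $\cT h\le(1-c)h$ on $\{|\mu|\le a'\}$. By \eqref{outer}, $\cT^jh\le\frac89h$ elsewhere. So $\alpha_n=\sup(\cT^nh/h)$ satisfies
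\[
\alpha_n\le\max\big((1-c)\alpha_{n-1},\tfrac89\alpha_{n-j}\big),\qquad n\ge j.
\]
The first terms are bounded by \eqref{theta}, and the lemma follows.

\smallskip\noindent{\it Choice for small $W$.}
Take $a=1$, $a'=\sqrt W$ and $j=\delta=1$. As $W\to0$, we have $Z\to\infty$, and $\log\xi/\log(1/W)$ converges in law to the uniform distribution on $[-1,1]$. So \eqref{weight} gives $\cT1(\mu)\le3/4+o(1)$ for $|\mu|>a'$. This is \eqref{outer}.

For $|\mu|\le a'$, put $\gamma=\min(|\mu|W^{-3/2},1)$. If $\xi\ge1$, then $|\Phi|\le2|\mu|\le\gamma$. If $\xi\le W^{4/5}$, then
\[
|\Phi|\ge\tfrac12\min(|\mu|\xi^{-2},\xi^{-1})\ge3\gamma .
\]
Both events have probability at least $1/20$ for small $W$. Whatever $v$ is, $|\Phi+v|\ge\gamma$ on one of them. So the left side of \eqref{inner} is at least $\gamma/200$. The right side is at most $(\sqrt W+C/Z)\gamma$.

\smallskip\noindent{\it Choice for general $W$.}
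By \eqref{theta}, we can fix $a$ with $\theta\le g$ on $\{|\mu|\le a\}$. Since $\tE\xi^{1/2}=1/\lambda\ge2$, we have $\tE\xi^{-2}=\tE\xi^2\ge16$. The median of $\xi^{-2}$ is $1$, so
\[
\inf_{v\in\C}\tE|\xi^{-2}+v|=\tE|\xi^{-2}-1|\ge15 .
\]
As $\mu\to0$, we have $\Phi/\mu\to\xi^{-2}$. Apply Fatou's lemma along sequences for which $v/\mu$ converges in $\C\cup\{\infty\}$. It gives
\[
\liminf_{\mu\to0}\ \inf_v\ \tE g(\Phi+v)/g(\mu)\ge15 .
\]
So \eqref{inner} holds for small $a'$.

For \eqref{outer}, let $\mu_1=\mu$ and $\mu_{i+1}=\Phi(\xi_i,\mu_i)+b_i$. Then $\cT^j1(\mu)=\tE|\mathcal D|^{-1/2}$, with $\mathcal D=\prod_{i\le j}(1-\mu_i/\xi_i)$. By induction, $\mathcal D$ is affine in $\mu$, with coefficients polynomial in the $b_i$ and $1/\xi_i$. When all $b_i$ vanish,
\[
\mathcal D=1-\mu\Theta_j,\qquad\Theta_j=\sum_{i=1}^j\frac1{\xi_1^2\cdots\xi_{i-1}^2\,\xi_i}.
\]
The symmetric random walk $\sum\log\xi_i$ is negative infinitely often, and the next $\xi_i$ is less than $1$ at infinitely many of these times. So $\Theta_j\to\infty$ a.s. Also $\partial\log\Theta_j/\partial\log\xi_1\le-1$, so the density of $\log\Theta_j$ is at most $1/Z$. The variables $|1-\mu\Theta_j|^{-1/2}$ are thus uniformly integrable, and we can fix $j$ with
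\[
\sup_{|\mu|\ge a'}\tE|1-\mu\Theta_j|^{-1/2}\le1/2 .
\]
For this $j$, $|\mathcal D|^{-1/2}$ is bounded in $L^{3/2}$ uniformly in $\mu$ and $b$, since $\sup_\mu\tE|1-\mu/\xi|^{-3/4}<\infty$. If $[b]\to0$ and $\mu\to\mu_*\in\C\cup\{\infty\}$, it converges in law to $|1-\mu_*\Theta_j|^{-1/2}$. By compactness, \eqref{outer} holds for small $\delta$.
\end{proof}

\subsection{End of the proof}
We first show that $[b(z)]<\delta$ on a half-disc $\{z\in\C_+:|z|<\eps\}$. The resolvent identity on $T_y$ between $z$ and $-s$, with $s\downarrow0$, gives
\[
|\mu_y|\le\frac{|z|}W\sum_{x\in T_y}\ \prod_{y'\in(y,x]}W^2|\Gamma_{y'}(z)|\,\Gamma_{y'}(0).
\]
Suppose that $[b(z)]=\delta$. Apply the Cauchy--Schwarz inequality, \eqref{transfer}, and Lemma~\ref{Lcontr} with $\delta'=\delta$. This gives
\[
\E|\mu_y|^{1/4}\le C|z|^{1/4}\sum_n(K\lambda)^ne^{-cn/2}\le C'|z|^{1/4}.
\]
For small $|z|$ this makes $[b(z)]$ smaller than $\delta$, a contradiction. So $[b(z)]\ne\delta$ on a half-disc. It is continuous there and tends to $0$ along the imaginary axis, which proves the claim.

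Next, for each $E>0$, we have $\liminf_{\eta\downarrow0}[b(E+\mathrm i\eta)]>0$. Otherwise, along a subsequence, the i.i.d.\ terms $\Phi$ in $b$ would converge in probability to $v=-E/(W(K-1))\ne0$. By \eqref{mu}, $\mu_y$ would converge to $v$ as well. This is impossible, since $\Phi(\xi,v)$ is not constant.

Lemma~\ref{Lcontr}, \eqref{rec} and \eqref{transfer} now give, for each $E\in(0,\eps)$ and uniformly in small $\eta$,
\[
\E\|\phi_o\|^{1/2}\le\sum_x\E|\phi_o(x)|^{1/2}\le C\sum_n(K\lambda)^ne^{-cn}<\infty .
\]
Hence $\sup_\eta\|\phi_o\|<\infty$ a.s. By (F3) and Lemma~\ref{Lcond}, the spectral measure of $\delta_o$ is a.s.\ pure point in $(0,\eps)$. The same holds at every vertex, which proves (ii).

If $K$ is large, then $K\lambda(W)\le1$ forces $W$ to be small, and Lemma~\ref{Lcontr} holds with $\delta=1$. The condition $[b]\le\delta$ is then automatic, so the argument applies to every $E>0$. This proves (iii).\qed

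\section{Eigenfunctions on $\Z^d$: proof of Theorem~\ref{T3}}\label{S9}
\begin{proof}[Proof of Theorem~\ref{T3}(i)]
In this proof constants may depend on $\beta$. For a function on the vertices or edges of $\Lambda_{n+1}$, write $|f|_p=(|\Lambda_n|^{-1}\sum|f|^p)^{1/p}$. By Proposition~\ref{Pmom} and the ergodic theorem, $|\psi^{\pm1}|_p$ is a.s.\ bounded in $n$ for every $p$.

Let $\varphi=\psi f$ be an eigenfunction of $H_{\Lambda_n}$ with eigenvalue $E$, extended by zero. Put $r=2d/(d-1)$. The $\ell^1$ Sobolev inequality applied to $|f|^2$, followed by H\"older's inequality, gives
\[
|f|_r^2\le Cn\,\big|\nabla|f|^2\big|_1\le Cn\,|c_{xy}^{1/2}\nabla f|_2\,|c_{xy}^{-1/2}|_{2d}\,|f|_r .
\]
By \eqref{gs}, $|f|_r\le Cn\sqrt E\,|\varphi|_2$. Hence $|\varphi|_{r'}\le Cn\sqrt E\,|\varphi|_2$ for a fixed $r'\in(2,r)$. Interpolating $|\varphi|_2$ between $|\varphi|_1$ and $|\varphi|_{r'}$, we get $\pr(\varphi)\ge c(n^2E)^{-C}$.

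Now take $i$ non-zero smooth functions $f_l$ with disjoint compact supports in $(-1,1)^d$. The functions $\psi(x)f_l(x/n)$ have energy $O(n^{d-2})$, by \eqref{gs}, and squared norm at least $cn^d$. The min--max principle gives $E_{n,i}=O(n^{-2})$. This proves the first assertion.

Let $Q(x)$ be the supremum in the second assertion. On $[0,\infty)$, the function $e^{-tE}$ is an average of $e^{\mathrm i\tau E}$ over a Cauchy variable $\tau$. So $k_t(o,x)\le Q(x)+e^{-\eps t}$. The bound \eqref{L2} did not use non-amenability. It shows that a.s., along integer times,
\[
\psi(o)=\lim_{t\to\infty}\sum_{|x|\le t^2}k_t(o,x)\psi(x).
\]
By Proposition~\ref{Pmom} and the Borel--Cantelli lemma, $\psi(x)\le C(1+|x|)^\alpha$. It follows that
\[
\psi(o)\le C\liminf_{t\to\infty}\sum_x(1+|x|)^\alpha\min(k_t(o,x),Q(x)).
\]
If $\sum|x|^\alpha Q(x)$ were finite, dominated convergence would give $\psi(o)=0$, a contradiction.
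\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(ii)]
Let $f_\eps(x)=\eps\sum_yG_{-\eps}(x,y)$. We have $\|\eps(H_{\Lambda_n}+\eps)^{-1}\1\|^2\le|\Lambda_n|$. By stationarity and monotonicity in the domain, this implies $\E f_\eps(o)^2\le1$.

We can write $f_\eps(o)=Y/(\zeta_o+r_\eps)$, where $Y=\eps\sum_y\phi_o(y)$ and $r_\eps=-m_o(-\eps)>0$ are functions of $\beta_{V\setminus o}$. We have $r_\eps\to0$ as $\eps\to0$. By recurrence and Lemma~\ref{Lcond}, $\zeta_o$ is independent of $\beta_{V\setminus o}$ and has density $q_0$. Since $q_0(\zeta)$ is of order $\zeta^{-1/2}$ near $0$,
\[
\big(\E(\zeta_o+r)^{-1}\big)^2\le\min(1,C\sqrt r)\,\E(\zeta_o+r)^{-2},\qquad r>0 .
\]
Conditioning on $\beta_{V\setminus o}$ and applying the Cauchy--Schwarz inequality, we get
\[
\E f_\eps(o)\le\big(\E\min(1,C\sqrt{r_\eps})\big)^{1/2}\longrightarrow0 .
\]

If $\varphi$ is an eigenfunction of $H_{\Lambda_n}$ with eigenvalue at most $\eps$, then
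\[
\Big(\sum|\varphi|\Big)^2\le\langle\1,(H_{\Lambda_n}+\eps)^{-1}\1\rangle\,\langle|\varphi|,(H_{\Lambda_n}+\eps)|\varphi|\rangle\le2\|\varphi\|^2\sum_{x\in\Lambda_n}f_\eps(x).
\]
By the ergodic theorem, the upper limit in the statement is at most $2\E f_\eps(o)$, which tends to $0$.
\end{proof}

\end{document}
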